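# The monodromy conjecture for Newton nondegenerate singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local topological monodromy conjecture of Denef and Loeser, and Igusa's local $p$-adic monodromy conjecture, for all Newton nondegenerate hypersurface singularities. There is no restriction on the dimension or on the Newton polyhedron. For generic coefficients with any prescribed support, we prove the strong form of both conjectures: the poles give roots of the Bernstein–Sato polynomial.

## 1. Introduction

Let $f=\sum_{v\in\mathcal A}a_vx^v\in\mathbb C[x_1,\dots,x_n]$, where $\mathcal A\subset\mathbb N^n\setminus\{0\}$ is finite and nonempty and all $a_v\neq0$. Its Newton polyhedron is $\operatorname{conv}(\mathcal A)+\mathbb R^n_{\ge0}$. We call $f$ *nondegenerate* if, for every compact face, the part of $f$ supported on that face defines a smooth hypersurface in the torus.

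Take an embedded resolution $\pi$ of $f$, with numerical data $(N_i,\nu_i)$ and open strata $E_I^\circ$. The local topological zeta function [DL2] is
$$Z_{\rm top}(s)=\sum_I\chi_{\rm top}\big(E_I^\circ\cap\pi^{-1}(0)\big)\prod_{i\in I}\frac1{N_is+\nu_i}.$$

Suppose $f$ is defined over a number field. Call a prime $\mathfrak p$ *good* if $f$ is $\mathfrak p$-integral and its reduction is nondegenerate with the same Newton polyhedron. If $f$ is nondegenerate, all but finitely many primes are good. For a multiplicative character $\chi$ of the residue field $\mathbb F_q$, Igusa's local zeta function is
$$Z_{\mathfrak p}(s,\chi)=\int_{|x_1|,\dots,|x_n|<1}\chi(\overline{\operatorname{ac}}\,f(x))\,|f(x)|^s\,dx,$$
where $\overline{\operatorname{ac}}$ is the angular component modulo $\mathfrak p$. (Characters of higher conductor give no poles for almost all $\mathfrak p$; see [D].)

By a *zeta pole* of $f$ we mean a pole of $Z_{\rm top}$, or the real part of a pole of some $Z_{\mathfrak p}(s,\chi)$ with $\mathfrak p$ good. Zeta poles are negative rational numbers. A *nearby eigenvalue* is a number that occurs as a monodromy eigenvalue on the cohomology of the Milnor fibre at points of $f^{-1}(0)$ arbitrarily close to $0$, possibly at $0$ itself.

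The *monodromy conjecture* [D, DL2] says that $e^{2\pi is_0}$ is a nearby eigenvalue for every zeta pole $s_0$. The *strong monodromy conjecture* says that $s_0$ is a root of the local Bernstein–Sato polynomial $b_{f,0}$. By Malgrange and Kashiwara [M2, K], the roots of $b_{f,0}$ are rational, and their exponentials are exactly the nearby eigenvalues.

**Theorem A.** *Let $f$ be nondegenerate. If $s_0$ is a zeta pole of $f$, then $e^{2\pi is_0}$ is a nearby eigenvalue of $f$.*

**Theorem B.** *For every $\mathcal A$ there is a dense Zariski open set of coefficient vectors $(a_v)\in\mathbb C^{\mathcal A}$ for which every zeta pole of $f$ is a root of $b_{f,0}$.*

### Previous results

Loeser proved the conjectures for plane curves [L1]. For nondegenerate singularities the following cases were known.

- The strong form holds under non-resonance conditions on the polyhedron (Loeser [L2]).
- For $n=3$, Theorem A is due to Lemahieu and Van Proeyen [LV] in the topological case and to Bories and Veys [BV] in the $p$-adic case.
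- For $n=4$, the topological case is due to Esterov, Lemahieu and Takeuchi [ELT].
- Budur and van der Veer [BvdV] treated large dilates of convenient polyhedra.
- Larson, Payne and Stapledon [LPS] proved the motivic eigenvalue conjecture for simplicial Newton polyhedra and for $n=3$. They point out that the topological conjecture remained open even for isolated nondegenerate singularities.

See also the account in Esterov [E], who proves the strong form for poles of order at least $n-1$ of arbitrary polynomials.

We do not prove the motivic version with coefficients in the Grothendieck ring of varieties. Nor do we prove the strong form for every nondegenerate choice of coefficients.

### Method

Our starting point is the relation between local $h$-polynomials and Kazhdan–Lusztig–Stanley (KLS) functions studied in [S, KS, St]. The main obstacle in earlier work was to classify the configurations of faces whose candidate poles cancel. We avoid any classification.

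In §3 we expand the zeta functions in the KLS basis of the poset of compact faces. In §4 we identify each basis term with the Hilbert series of a twisted de Rham complex, whose support controls the poles. The decomposition theorem reduces the study of this support to a calculation on one simplex. In §5 we show that each surviving simplex yields a hypergeometric series that forces a root of the generic Bernstein–Sato polynomial.

Several ideas are borrowed. The complex in §4 is modelled on Borisov's [Bo]. The condition on base directions in §2 comes from [LPS], and Lemma 5.1 is a geometric counterpart of their nonvanishing theorem for local $h$-polynomials. The series in §5 are the Gamma series of [GKZ], with cohomological coefficients as in [BH]. Deducing a root from an asymptotic expansion goes back to Malgrange [M1].

## 2. Critical cones

Let $\Lambda=\mathbb Z^n\times\mathbb Z$, with dual lattice $M$. Write elements of $M$ as $m=(w,h)$, put $|w|=\sum w_i$, and let $e_1^*,\dots,e_n^*\in M$ be the first $n$ coordinate functions. Let $K$ be the cone spanned by the set $\mathcal G$ of *generators*
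$$\hat v=(v,1)\quad(v\in\mathcal A),\qquad \hat e_j=(e_j,0)\quad(1\le j\le n).$$
It is pointed and full-dimensional. Its dual is $K^\vee=\{w\ge0,\ h\ge-N(w)\}$, where $N(w)=\min_{v\in\mathcal A}\langle w,v\rangle$.

A face of $K$ is *bounded* if it contains no $\hat e_j$. The poset $\mathcal B$ of bounded faces consists of $0$ and the cones over the compact faces of the Newton polyhedron. Dimensions always refer to cones. For $\tau\in\mathcal B$ put $f_\tau=\sum_{\hat v\in\tau}a_vx^v$. Let $\operatorname{Vol}(\tau)$ be the normalized volume of the corresponding compact face, with $\operatorname{Vol}(0)=1$.

Define heights on $\mathcal G$ by $\omega_0(\hat v)=0$ and $\omega_0(\hat e_j)=-1$. Fix a generic $\omega_1:\mathcal G\to\mathbb R$. For all small $\delta>0$, the heights $\omega=\omega_0+\delta\omega_1$ induce the same regular triangulation $\mathcal T$ of $K$, which refines the subdivision induced by $\omega_0$. We identify a cone of $\mathcal T$ with its set of generators. Then:

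- **(T1)** For each $G\in\mathcal T$ there is a linear form $m$ with $\omega\ge m$ on $\mathcal G$ and equality exactly on $G$.
- **(T2)** There is a convex function $\varphi$ on $K$ that is linear on the cones of $\mathcal T$ and equals $\omega_0$ on their generators.
- **(T3)** A cone of $\mathcal T$ containing no $\hat e_j$ lies in a bounded face. We call such cones *bounded*.

To see (T3), note that a cell of the $\omega_0$-subdivision is the zero set in $\mathcal G$ of a nonnegative function $\omega_0+m$. Then $m\in K^\vee$ and $m(\hat e_j)\ge1$ for all $j$. So the $\hat v$ in the cell lie in the bounded face $K\cap m^\perp$.

Let $u\in G\in\mathcal T$. An index $i\le n$ is a *base direction* of $u$ in $G$ if $u_i=1$ and $u'_i=0$ for all other $u'\in G$. For a rational number $\beta>0$ put
$$\xi=(1,\dots,1,\beta).$$

**Definition 2.1.** A cone $G\in\mathcal T$ is *$\beta$-critical* if $G\subset\partial K$, $\xi\in\operatorname{span}G$, and no generator of the form $\hat v$ in $G$ has exactly one base direction in $G$.

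For example, let $k\geq2$ and $\beta=1+1/k$. The cone over the compact edge is $\beta$-critical for $x_1x_2+x_3^k$. It is not $\beta$-critical for the smooth function $x_1+x_2^k$.

Theorems A and B will follow from the next two results.

**Theorem 2.2.** *If $f$ is nondegenerate and $-\beta\ne-1$ is a zeta pole of $f$, then $\mathcal T$ has a $\beta$-critical cone.*

**Theorem 2.3.** *If $\mathcal T$ has a $\beta$-critical cone and the $a_v$ are algebraically independent over $\mathbb Q$, then $b_{f,0}(-\beta)=0$.*

## 3. The KLS expansion of the zeta functions

For $\rho\le\tau$ in $\mathcal B$, let $\kappa(\rho,\tau)=(q-1)^{\dim\tau-\dim\rho}$ be the Eulerian kernel. Its left KLS function $g(\rho,\tau;q)$ is the toric $g$-polynomial of $[\rho,\tau]$. It is characterized in the incidence algebra by
$$g(\rho,\rho)=1,\qquad 2\deg g(\rho,\tau)<\dim\tau-\dim\rho\ \ (\rho<\tau),\qquad g^{\rm rev}=g\kappa,$$
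where $g^{\rm rev}(\rho,\tau;q)=q^{\dim\tau-\dim\rho}g(\rho,\tau;q^{-1})$; see [S, St].

For $m=(w,h)\in K^\vee\cap M$ put $\tau(m)=K\cap m^\perp$ and $[m]=q^{-|w|}T^{-h}$. For $\tau,\rho\in\mathcal B$ define
$$S_\tau=\sum_{\tau(m)=\tau}[m],\qquad R_\rho=\sum_{\tau\in\mathcal B,\ \tau\ge\rho}g(\rho,\tau;q)\,(1-q)^{n+1-\dim\tau}S_\tau.$$
These series make sense because $C|w|+h>0$ on $K^\vee\setminus0$ for large $C$. They are rational functions of $q$ and $T$. Summing over $h$ gives
$$S_0=\frac1{T-1}\sum_{\tau\in\mathcal B\setminus0}S_\tau.\tag{1}$$

### 3.1. Sheaves on the bounded faces

Let $A_\tau$ be the ring of complex polynomial functions on $\operatorname{span}\tau$, with linear forms in degree one. A *sheaf* on $\mathcal B$ is a family of graded $A_\tau$-modules $\mathcal F_\tau$ with compatible restriction maps to faces. It is *pure* if each $\mathcal F_\tau$ is free of finite rank and surjects onto $\varprojlim_{\sigma<\tau}\mathcal F_\sigma$.

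We use the decomposition theorem and stalk formula for fans [BBFK, BL, Ka]:

> Every pure sheaf is a direct sum of shifts of sheaves $\mathcal L^\rho$, $\rho\in\mathcal B$. The stalk $\mathcal L^\rho_\tau$ vanishes unless $\tau\ge\rho$. In that case the degrees of its free generators are counted by $g(\rho,\tau;q)$.

Let $E\in\mathcal T$ be bounded, possibly empty. Let $\mathcal F^E_\tau$ have as basis the monomials $y^\mu$ in variables $y_u$, $u\in\mathcal G$, for which $E\cup\operatorname{supp}\mu$ is a cone of $\mathcal T$ contained in $\tau$. A linear form $m$ acts as $\sum m(u)y_u$, with all other monomials set to zero.

If $E\subset\tau$, this is the face ring of the star of $E$ in $\mathcal T|_\tau$. That ring is Cohen–Macaulay, so it is free over $A_\tau$. Its rank is the number $r(E,\tau)$ of maximal cones of $\mathcal T|_\tau$ containing $E$. The surjectivity condition holds monomial by monomial, so $\mathcal F^E$ is pure.

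Let $\ell(E,\rho)$ be the total multiplicity of $\mathcal L^\rho$ in $\mathcal F^E$; it is the value at $1$ of a local $h$-polynomial. Comparing ranks gives
$$r(E,\tau)=\sum_{\rho\le\tau}\ell(E,\rho)\,g(\rho,\tau;1).\tag{2}$$

Call $E$ *apex-free* if none of its generators has a base direction in $E$. Call $\rho\in\mathcal B$ *active* if $\ell(E,\rho)>0$ for some apex-free bounded cone $E$.

For $\gamma\in\{0\}\times\mathbb Q\subset\Lambda_{\mathbb Q}$, put $\operatorname{Vol}_\gamma(\tau)=\operatorname{Vol}(\tau)$ if $\gamma\in\Lambda+\operatorname{span}\tau$, and $\operatorname{Vol}_\gamma(\tau)=0$ otherwise. Define integers $d_\gamma(\rho)$ by
$$\operatorname{Vol}_\gamma(\tau)=\sum_{\rho\le\tau}d_\gamma(\rho)\,g(\rho,\tau;1).\tag{3}$$

**Lemma 3.1.** *If $\rho$ is not active, then $d_\gamma(\rho)=0$.*

*Proof.* Let $\operatorname{box}_\gamma(E)$ count the points of $\gamma+\Lambda$ of the form $\sum_{u\in E}c_uu$ with all $0<c_u<1$. Counting points in the half-open parallelepipeds of the maximal cones of $\mathcal T|_\tau$ gives
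$$\operatorname{Vol}_\gamma(\tau)=\sum_E\operatorname{box}_\gamma(E)\,r(E,\tau).$$
By (2), $d_\gamma(\rho)=\sum_E\operatorname{box}_\gamma(E)\ell(E,\rho)$. If $u$ has base direction $i$ in $E$, then the $i$-th coordinate of such a point would be $c_u\notin\mathbb Z$. So $\operatorname{box}_\gamma(E)=0$ unless $E$ is apex-free. ∎

### 3.2. Only active faces contribute

**Proposition 3.2.** *Let $f$ be nondegenerate. Then*
$$Z_{\rm top}(s)=(-1)^n\frac{s}{s+1}\sum_{\rho\ \rm active}d_0(\rho)\lim_{q\to1}R_\rho(q,q^{-s}).$$
*For good $\mathfrak p$ and $T=q^{-s}$, there are constants $p_\rho$ with*
$$Z_{\mathfrak p}(s,\chi)=c(T)\sum_{\rho\ \rm active}p_\rho R_\rho(q,T).$$
*Here $c(T)=(T-1)/(q-T)$ if $\chi$ is trivial, and $c(T)=1$ otherwise.*

*Proof.* **The topological case.** Put $J_\tau=\lim_{q\to1}(q-1)^{n+1-\dim\tau}S_\tau(q,q^{-s})$. The formula of Denef and Loeser [DL2, Théorème 5.3] reads
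$$Z_{\rm top}=\sum_{\dim\tau=1}J_\tau-\frac s{s+1}\sum_{\dim\tau\ge2}(-1)^{\dim\tau}\operatorname{Vol}(\tau)J_\tau,$$
with $\tau$ ranging over $\mathcal B$. By (1), $J_0=-s^{-1}\sum_{\dim\tau=1}J_\tau$. Hence
$$Z_{\rm top}=-\frac s{s+1}\sum_{\tau\in\mathcal B}(-1)^{\dim\tau}\operatorname{Vol}(\tau)J_\tau.$$
Substitute (3) and apply Lemma 3.1.

**The $p$-adic case.** Split the domain according to $w=\operatorname{ord}x$ and the angular components of the $x_i$ modulo $\mathfrak p$. Let $\tau=\tau(w,-N(w))$. On a class where the reduction of $f_\tau$ is nonzero, the integrand is constant. On a class where it vanishes, nondegeneracy makes $f$ equidistributed in $\mathfrak p^{N(w)+1}$. Let $n_\tau$ count the zeros of $f_\tau$ in $(\mathbb F_q^\times)^n$. We obtain
$$q^nZ_{\mathfrak p}(s,1)=\sum_{\tau\ne0}\Big((q-1)^n+qn_\tau\frac{T-1}{q-T}\Big)S_\tau,$$
and, for $\chi\ne1$ with $\chi(0)=0$,
$$q^nZ_{\mathfrak p}(s,\chi)=\sum_{\tau\ne0}\ \sum_{x\in(\mathbb F_q^\times)^n}\chi(f_\tau(x))\,S_\tau.$$

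Fix a nontrivial additive character $\Psi$ and put
$$\mathcal E_\tau=\sum_{(x,t)\in(\mathbb F_q^\times)^{n+1}}\chi^{-1}(t)\Psi(tf_\tau(x)).$$
For $\chi=1$ this equals $qn_\tau-(q-1)^n$, and $\mathcal E_0=(q-1)^{n+1}$. For $\chi\neq1$ it is a Gauss sum times $\sum_x\chi(f_\tau(x))$. Using (1), in both cases $Z_{\mathfrak p}(s,\chi)$ is a constant multiple of $c(T)\sum_{\tau\in\mathcal B}\mathcal E_\tau S_\tau$.

Let $\mathbb T_\tau=\operatorname{Spec}\mathbb F_q[\Lambda\cap\operatorname{span}\tau]$, a quotient of $\mathbb G_m^{n+1}$. Identify the characters of $(\mathbb F_q^\times)^{n+1}$ with $\frac1{q-1}\Lambda/\Lambda$, and represent $\chi^{-1}(t)$ by $\gamma\in\{0\}\times\mathbb Q$. This character descends to $\mathbb T_\tau$ exactly when $\gamma\in\Lambda+\operatorname{span}\tau$.

In that case, consider the associated Kummer sheaf $\mathcal K$ on $\mathbb T_\tau$, tensored with the Artin–Schreier sheaf of $tf_\tau$. By [DL1] and [Fu, Theorem 0.1], nondegeneracy implies that its compactly supported cohomology is concentrated in degree $\dim\tau$ and has dimension $\operatorname{Vol}(\tau)$. By duality the same holds for ordinary cohomology. Denote these two Frobenius modules by $H_\tau$ and $H'_\tau$. If the character does not descend, put $H_\tau=H'_\tau=0$. The trace formula gives
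$$\mathcal E_\tau=(-1)^{n+1}(1-q)^{n+1-\dim\tau}\operatorname{tr}H_\tau.\tag{4}$$
By Deligne's theorem [De], $H_\tau$ has weights at most $\dim\tau$, and $H'_\tau$ has weights at least $\dim\tau$.

We work in the Grothendieck group of Frobenius modules, where $q$ acts as a Tate twist. We claim that
$$H'_\tau=\sum_{\sigma\le\tau}H_\sigma\,\kappa(\sigma,\tau).\tag{5}$$
We may assume that the character descends to $\mathbb T_\tau$. Let $j$ embed $\mathbb T_\tau$ in $\operatorname{Spec}\mathbb F_q[\Lambda\cap\tau]$. The function $tf_\tau$ extends to this variety and restricts to $tf_\sigma$ on the orbit $\mathbb T_\sigma$.

Contracting the transverse slice shows that the stalks of $Rj_*\mathcal K$ along $\mathbb T_\sigma$ are the cohomology of $\mathcal K$ on the fibres of $\mathbb T_\tau\to\mathbb T_\sigma$. This vanishes if $\mathcal K$ does not descend to $\mathbb T_\sigma$. Otherwise its class is $(1-q)^{\dim\tau-\dim\sigma}$ times the descended sheaf. Ordinary and compactly supported cohomology have the same class in the Grothendieck group [La], so summing over orbits proves (5).

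Define virtual modules $P_\rho$ by $H_\tau=\sum_{\rho\le\tau}P_\rho\,g(\rho,\tau)$. By (5) and $g\kappa=g^{\rm rev}$,
$$P_\tau=H_\tau-\sum_{\rho<\tau}P_\rho\,g(\rho,\tau)=H'_\tau-\sum_{\rho<\tau}P_\rho\,g^{\rm rev}(\rho,\tau).$$
Suppose inductively that $P_\rho$ is pure of weight $\dim\rho$ for $\rho<\tau$. By the degree bound on $g$, the first sum has weights less than $\dim\tau$, and the second has weights greater than $\dim\tau$. Therefore $P_\tau$ is pure and equals the part of $H_\tau$ of weight $\dim\tau$.

Thus $P_\rho$ is an actual module, and by (3) its dimension is $d_\gamma(\rho)$. By Lemma 3.1 it vanishes unless $\rho$ is active. Finally, (4) gives
$$\sum_\tau\mathcal E_\tau S_\tau=(-1)^{n+1}\sum_\rho\operatorname{tr}(P_\rho)R_\rho.\qquad∎$$

## 4. Cancellation of poles

**Proposition 4.1.** *Suppose $\mathcal T$ has no $\beta$-critical cone, and let $\rho$ be active. Then $R_\rho$ is a Laurent polynomial in $q,T$ divided by a product of factors $1-[m]$ with $m(\xi)\ne0$.*

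*Proof of Theorem 2.2, assuming Proposition 4.1.* Suppose $\beta\neq1$ and there is no $\beta$-critical cone. On the line $\operatorname{Re}s=-\beta$, each $[m]$ in the denominator has absolute value $q^{-m(\xi)}\neq1$. By Proposition 3.2, $Z_{\mathfrak p}$ has no pole on that line.

For the topological case, put $q=e^\varepsilon$ and expand $R_\rho(q,q^{-s})$ as a Laurent series in $\varepsilon$. Its coefficients are rational functions of $s$ whose denominators are products of the forms $|w|-sh$. These forms take the nonzero values $m(\xi)$ at $s=-\beta$. The limit as $q\to1$ is the constant coefficient, so it is regular at $-\beta$. ∎

We prove Proposition 4.1 in three steps.

### 4.1. A complex with Hilbert series $R_\rho$

Let $Y=\operatorname{Spec}\mathbb C[K^\vee\cap M]$, and write $z^m$ for monomials. Let $M^+$ be the set of $(w,h)\in K^\vee\cap M$ with all $w_i>0$. These are exactly the $m$ for which $\tau(m)$ is bounded. For a pure sheaf $\mathcal F$ put
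$$C(\mathcal F)=\bigoplus_{m\in M^+}z^m\otimes\mathcal F_{\tau(m)}\otimes\textstyle\bigwedge^\bullet M_{\mathbb C}.$$
This is a $\mathbb C[Y]$-module: $z^{m'}$ acts through the restriction $\mathcal F_{\tau(m)}\to\mathcal F_{\tau(m+m')}$.

Let $\partial$ be the Koszul differential for the action of $M_{\mathbb C}$ on the stalks. Let
$$d_W=\sum_{i=1}^nz^{e_i^*}\,e_i^*\wedge,$$
which corresponds to wedging with the differential of $W=\sum_iz^{e_i^*}$. Both operators are $\mathbb C[Y]$-linear and square to zero. They anticommute because $e_i^*$ vanishes on $\tau(m+e_i^*)$.

Give $z^m\otimes\mathcal F^k_{\tau(m)}\otimes\bigwedge^jM_{\mathbb C}$ cohomological degree $2k+j$ and *weight* $q^{k+j}[m]$. Then $\partial+d_W$ has degree one and preserves weights. Each term of the resulting complex is a finitely generated $\mathbb C[Y]$-module. The construction commutes with direct sums in $\mathcal F$.

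**Lemma 4.2.** *The total cohomology of $C(\mathcal L^\rho)$ is finitely generated over $\mathbb C[Y]$. The alternating sum of its Hilbert series by weight is $R_\rho$.*

*Proof.* Filter by $k+j$, so that the first page of the spectral sequence is the cohomology of $\partial$. Since $\mathcal L^\rho_\tau$ is free over $A_\tau$, its Koszul homology is $\overline{\mathcal L}{}^\rho_\tau\otimes\bigwedge^\bullet\tau^\perp$, where the bar denotes reduction modulo linear forms. So the first page lies in finitely many degrees and is finitely generated. A given $m$ with $\tau(m)=\tau\ge\rho$ contributes $[m]\,g(\rho,\tau;q)(1-q)^{n+1-\dim\tau}$ to the alternating Hilbert series. ∎

### 4.2. Passing to the triangulation

Let $\pi:\widetilde Y\to Y$ be the proper toric morphism given by $\mathcal T$. For $G\in\mathcal T$, write $U_G$, $O(G)$ and $V(G)$ for the affine chart, the orbit and the orbit closure. For a bounded cone $F$, let $\mathcal J_F\subset\mathcal O_{V(F)}$ be the ideal sheaf of the reduced divisor $V(F)\cap\bigcup_jV(\hat e_j)$.

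**Lemma 4.3.** *The sheaf $\mathcal J_F$ has no higher cohomology. Its global sections have basis $\{z^m:m\in M^+,\ F\subset\tau(m)\}$.*

*Proof.* Let $m\in M\cap F^\perp$. Let $L_m$ be the induced subcomplex of the link of $F$ on the generators $\hat v$ with $m(\hat v)<0$ and $\hat e_j$ with $m(\hat e_j)\le0$. By [CLS, Theorem 9.1.3], $H^p(\mathcal J_F)_m=\widetilde H^{p-1}(L_m)$.

For small $\varepsilon>0$, the vertices of $L_m$ are exactly the vertices of the link on which $m+\varepsilon\varphi$ is negative. By (T2), this function vanishes on $F$ and induces a convex function on the convex support of the fan of $V(F)$. The set where it is negative is convex and deformation retracts onto $L_m$. So $L_m$ is empty or contractible, and the higher cohomology vanishes.

If $m\in M^+$, then $L_m$ is empty. Conversely, suppose $L_m$ is empty. Then $m\ge0$ on the star of $F$, so $m\in K^\vee$ by convexity. Choose a maximal cone of $\mathcal T|_{\tau(m)}$ containing $F$. It contains no $\hat e_j$, so $\tau(m)$ is bounded by (T3). ∎

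Fix a bounded cone $E$. Define a complex of coherent sheaves on $\widetilde Y$ by
$$\widetilde C=\bigoplus_\mu y^\mu\,\mathcal J_{E\cup\operatorname{supp}\mu}\otimes\textstyle\bigwedge^\bullet M_{\mathbb C},$$
summed over those $\mu$ for which $E\cup\operatorname{supp}\mu$ is a bounded cone of $\mathcal T$. The variable $y_u$ acts by restriction $\mathcal J_F\to\mathcal J_{F\cup\{u\}}$, or by zero if $F\cup\{u\}$ is not a bounded cone. The differential is $\partial+d_W$ as before.

By Lemma 4.3, the terms of $\widetilde C$ are acyclic and its complex of global sections is $C(\mathcal F^E)$. Let $\Sigma\subset V(E)$ be the support of the cohomology sheaves of $\widetilde C$. It follows that
$$\operatorname{Supp}H^\bullet(C(\mathcal F^E))\subset\pi(\Sigma).\tag{6}$$

**Lemma 4.4.** *Let $E\subset G\in\mathcal T$. If some $\hat v\in G\setminus E$ has exactly one base direction in $G$, then $\Sigma\cap O(G)=\varnothing$.*

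*Proof.* Let $M_G$ be the set of $m\in M\cap G^\vee\cap E^\perp$ that are positive on every $\hat e_j\in G$. Put $G_m=G\cap m^\perp$. Then
$$\widetilde C(U_G)=\bigoplus_{m\in M_G}z^m\otimes\mathbb C[y_u:u\in G_m]\otimes\textstyle\bigwedge^\bullet M_{\mathbb C}.$$
The Koszul computation in Lemma 4.2 shows that this is quasi-isomorphic to its subcomplex
$$\Omega=\bigoplus_{m\in M_G}z^m{\textstyle\bigwedge^\bullet}G_m^\perp,\qquad d_W=\sum_{k:\,e_k^*\in E^\perp}z^{e_k^*}e_k^*\wedge.$$

Let $i$ be the base direction of $\hat v$. Put $\iota=z^{-e_i^*}\iota_{\hat v}$, where $\iota_{\hat v}$ is contraction with $\hat v$. We check that $\iota$ preserves $\Omega$. If $m(\hat v)=0$, then $\iota_{\hat v}$ kills $\bigwedge^\bullet G_m^\perp$. If $m(\hat v)\ge1$, then $m-e_i^*\in M_G$ and $G_{m-e_i^*}\subset G_m\cup\{\hat v\}$, so the image again lies in $\Omega$.

The anticommutator $\iota\, d_W+d_W\,\iota$ is multiplication by
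$$\sum_{k:\,e_k^*\in E^\perp}v_k\,z^{e_k^*-e_i^*}.$$
This function is regular on $U_G$, and it kills the cohomology of $\Omega$. Its $k$-th term is nonzero on $O(G)$ exactly when $k$ is a base direction of $\hat v$ in $G$. So the function equals $1$ on $O(G)$. ∎

### 4.3. Proof of Proposition 4.1

Choose an apex-free $E$ such that a shift of $\mathcal L^\rho$ is a direct summand of $\mathcal F^E$. By (6), the module $H=H^\bullet(C(\mathcal L^\rho))$ is supported on $\pi(\Sigma)$.

A positive multiple of $\xi$ defines a $\mathbb C^*$-action on $Y$ and on $\widetilde Y$. An orbit is fixed pointwise if the span of its cone contains $\xi$, and has no fixed point otherwise. The action scales all the $z^{e_i^*}$ by the same character, so the closed set $\Sigma$ is invariant.

We claim that $\pi(\Sigma)$ contains no fixed point other than the vertex $O(K)$. Suppose $y$ is such a point. Then $\Sigma\cap\pi^{-1}(y)$ is nonempty, complete and invariant, so it contains a fixed point. That point lies in an orbit $O(G)$ with $E\subset G\subset\partial K$ and $\xi\in\operatorname{span}G$.

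Since $G$ is not $\beta$-critical, some $\hat v\in G$ has exactly one base direction in $G$. If $\hat v$ belonged to $E$, this would also be a base direction in $E$, which is impossible because $E$ is apex-free. Lemma 4.4 now gives a contradiction, proving the claim.

The fixed locus of $Y$ is cut out by finitely many monomials $z^{m_1},\dots,z^{m_r}$ with $m_k(\xi)\neq0$. By the claim, $H/(z^{m_1},\dots,z^{m_r})H$ is supported at the vertex, so it is finite-dimensional. By the graded Nakayama lemma, $H$ is finitely generated over $\mathbb C[z^{m_1},\dots,z^{m_r}]$. Hence in each cohomological degree its Hilbert series has denominator $\prod_k(1-[m_k])$. Lemma 4.2 completes the proof. ∎

## 5. Critical cones give Bernstein–Sato roots

We prove Theorem 2.3. Write the $\beta$-critical cone as $F\sqcup\hat e_J$, where $\hat e_J=\{\hat e_j:j\in J\}$ and $F$ is bounded. Put $I=\{1,\dots,n\}\setminus J$ and $\mathcal G'=\mathcal G\setminus\hat e_J$. For $u\in\mathcal G'$, let $\bar u\in\mathbb N^I$ be its projection and let $\operatorname{ht}(u)\in\{0,1\}$ be its last coordinate.

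### 5.1. A fan and a cycle

Call a facet of $K$ *upper* if its inner normal is $(w,-N)$ with $N>0$. A facet containing $F\cup\hat e_J$ is upper, because its normal vanishes on $\xi$. The image of $K$ modulo the span of $\hat e_J$ is therefore
$$\{(x,r)\in\mathbb R^I_{\ge0}\times\mathbb R:\ 0\le r\le\psi(x)\},\qquad\psi(x)=\min\langle w,x\rangle/N,$$
where the minimum is over the upper facets containing $\hat e_J$. The link of $\hat e_J$ in $\mathcal T$ triangulates this cone.

Projecting the graph of $\psi$ gives a simplicial fan $\Delta$ with support $\mathbb R^I_{\ge0}$. Its cones correspond to the sets $\sigma\subset\mathcal G'$ for which $\sigma\cup\hat e_J$ belongs to $\mathcal T$ and lies in an upper facet. For each $\sigma\in\Delta$, that facet provides a linear form $\psi_\sigma=w/N$ with
$$\psi_\sigma(\bar u)\ge\operatorname{ht}(u)\quad\text{for all }u\in\mathcal G',\text{ with equality for }u\in\sigma.\tag{7}$$

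We have $F\in\Delta$. Since $\xi$ lies in the span of $F\cup\hat e_J$, there are rational numbers $c_u$ with
$$\mathbf 1=\sum_{u\in F}c_u\bar u,\qquad\beta=\sum_{u\in F}c_u,\tag{8}$$
where $\mathbf 1=(1,\dots,1)\in\mathbb Z^I$. Put $c_u=0$ for $u\notin F$. Partition $F$ into
$$E=\{u\in F: c_u\notin\mathbb Z\},\quad F_+=\{u\in F:c_u\in\mathbb Z_{>0}\},\quad F_-=\{u\in F:c_u\in\mathbb Z_{\le0}\}.$$
Call a subset of $\mathcal G'$ *full* if every coordinate $i\in I$ is positive on one of its members. A full cone of $\Delta$ has a complete orbit closure. By (8), $E\cup F_+$ is full.

From now on, orbits refer to the toric variety of $\Delta$. Let $X=V(E)$. For a ray $u$ of $\Delta$, let $D_u\in H^2(X,\mathbb C)$ be the restriction of its divisor class, divided by the lattice length of $\bar u$. For other $u\in\mathcal G'$ put $D_u=0$. Then $\sum_uD_u\bar u=0$. Write $D^S=\prod_{u\in S}D_u$.

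**Lemma 5.1.** *There is a linear functional $\Theta$ on $H^{\rm even}(X,\mathbb C)$ such that, for every class $\alpha$:*

1. *if $S\subset\mathcal G'\setminus E$ and $E\cup S$ is full, then $\Theta(D^S\alpha)=0$ unless $E\cup F_-\cup S\in\Delta$;*
2. *$\Theta(D^{F_+}\alpha)$ is the degree zero component of $\alpha$.*

*Proof.* Let $\pi:X\to\mathbb C^I$ be the natural proper map, with components $z_i$, and put $W=\sum z_i$. We first construct a subvariety $A\subset W^{-1}(0)$.

The function $z_i$ is not identically zero on $V(E\cup F_-)$ exactly when $u_i=0$ for all $u\in E\cup F_-$. In that case (8) gives $\sum_{u\in F_+}c_uu_i=1$, so $i$ is a base direction of some $u\in F_+$. Let $B(u)\subset I$ be the set of base directions of $u$ in $F\cup\hat e_J$. On $V(E\cup F_-)$ we thus have
$$W=\sum_{u\in F_+}W_u,\qquad W_u=\sum_{i\in B(u)}z_i.$$

The sets $B(u)$ are disjoint, and by criticality none is a singleton. The $z_i$ involved are independent characters of the torus $O(E\cup F_-)$. So there is a point $p$ of this torus at which every $W_u$ vanishes.

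Let $\mathbb T_+$ be the subtorus whose cocharacter space is spanned by $F_+$, and let $A$ be the closure of $\mathbb T_+p$. Each $W_u$ is an eigenvector for $\mathbb T_+$. Therefore
$$A\subset W^{-1}(0)\cap V(E\cup F_-),\qquad\dim A=|F_+|.$$

In the affine chart of $F$ in $V(E\cup F_-)$, the variety $A$ is a fibre of the retraction onto $O(F)$. So it meets $O(F)$ in one point. It misses $O(\sigma)$ for $\sigma\supsetneq F$. Indeed, a character in $\sigma^\vee\cap F^\perp$ that is not in $\sigma^\perp$ is a nonzero constant on $\mathbb T_+p$ and vanishes on $O(\sigma)$.

Thus $A$ meets the complete variety $V(E\cup F_+)$, of complementary dimension, in exactly one point. Since $X$ is an orbifold, their intersection number is positive.

Next we show that $[A]\in H^\bullet(X,\mathbb C)$ lifts to compactly supported cohomology. The map $\pi$ is a proper toric map with connected fibres onto a coordinate subspace. By the toric decomposition theorem [CMM, Theorem 5.1], $R\pi_*\mathbb C_X$ is a direct sum of shifted constant sheaves on coordinate subspaces.

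Every nonzero coordinate subspace meets the hyperplane $\sum z_i=1$. By proper base change, the kernel of $H^\bullet(X)\to H^\bullet(W^{-1}(1))$ therefore comes from the summands supported at the origin. These summands lift to $H^\bullet_c(X)$. The class $[A]$ lies in this kernel, so it has a lift $\theta\in H_c^\bullet(X)$.

Put $\Theta(\alpha)=\int_X\theta\alpha$, and let $E\cup S$ be full. If $E\cup S\notin\Delta$, then $D^S=0$. Otherwise $V(E\cup S)$ is complete, and $\Theta(D^S\alpha)$ is a positive multiple of $\int_{V(E\cup S)}[A]\alpha$. This vanishes unless $V(E\cup S)$ meets $A\subset V(E\cup F_-)$, which proves (1). For $S=F_+$, the positive intersection number gives (2) after rescaling $\Theta$. ∎

### 5.2. The Gamma series

Regard the $a_v$ as variables, and introduce further variables $t$ and $\eta_i$ for $i\in I$. Put
$$\zeta_{\hat v}=a_v\,t\prod_{j\in J}x_j^{v_j},\qquad\zeta_{\hat e_i}=\eta_i.$$
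We work with arbitrary formal sums of monomials in $a,t,x_J,\eta$ with rational exponents, each monomial multiplied by a polynomial in the logarithms of these variables. Differential operators with polynomial coefficients act on such sums, and no convergence is needed.

For $\nu\in\mathbb Z^I$ define
$$\Phi_\nu=\sum_l\Theta\Big(\prod_{u\in\mathcal G'}\frac{\zeta_u^{\,l_u+D_u}}{\Gamma(1+l_u+D_u)}\Big),$$
summed over $l\in-c+\mathbb Z^{\mathcal G'}$ with $\sum l_u\bar u=-\nu$. Each product is expanded in the nilpotent classes $D_u$. Shifting the summation index, and using $\sum D_u\bar u=0$, gives
$$\partial_{\zeta_u}\Phi_\nu=\Phi_{\nu+\bar u},\qquad\nu_i\Phi_\nu+\sum_{u\in\mathcal G'}u_i\,\zeta_u\Phi_{\nu+\bar u}=0\quad(i\in I).\tag{9}$$

Define a $\mathbb C[a,t,x_J]$-linear map on $\mathbb C[a,t,x]e^{tf}$ by
$$x_I^\mu e^{tf}\longmapsto\Phi_{\mu+\mathbf 1}.\tag{10}$$
By the first identity in (9), it commutes with $\partial_t$ and with $\partial_{x_j}$ for $j\in J$, and it turns $x_i$ into $\partial_{\eta_i}$ for $i\in I$. By the second identity with $\nu=\mu+\mathbf 1-e_i$, it turns $\partial_{x_i}$ into $-\eta_i$. So (10) is a formal Fourier transform in the variables $x_I$.

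Assign weights to monomials, ignoring logarithms, by
$$\operatorname{wt}a_v=\omega(\hat v),\quad\operatorname{wt}\eta_i=\omega(\hat e_i),\quad\operatorname{wt}x_j=-\omega(\hat e_j),\quad\operatorname{wt}t=0.$$

**Lemma 5.2.** *Every term of $\Phi_{\mathbf 1}$ has $t$-exponent at most $-\beta$. Let $\Phi^0$ be the part with exponent exactly $-\beta$. For every sufficiently small $\delta>0$,*
$$\Phi^0=C\zeta^{-c}+(\text{terms of strictly greater weight}),\qquad C\in\mathbb C^*.$$

*Proof.* For an index $l$ put $S=\{u:l_u\in\mathbb Z_{<0}\}$. The function $1/\Gamma$ has simple zeros at the nonpositive integers and no other zeros. So the term indexed by $l$ is $\zeta^l\Theta(D^S\alpha_l)$, where $\alpha_l$ is a polynomial in the logarithms with cohomological coefficients, and its degree zero component is a nonzero constant. For $l=-c$ we have $S=F_+$, so Lemma 5.1(2) gives the term $C\zeta^{-c}$.

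In general $E\cup S$ is full, because it contains every $u$ with $l_u<0$ and $\sum l_u\bar u=-\mathbf 1$. Suppose the term indexed by $l$ is nonzero. Then $\sigma=E\cup F_-\cup S$ belongs to $\Delta$, by Lemma 5.1(1).

Put $k=l+c$, so that $\sum k_u\bar u=0$. For $u\notin\sigma$ we have $l_u\ge0$ and $c_u\ge0$, hence $k_u\ge0$. By (7),
$$\sum k_u\operatorname{ht}(u)\le\sum k_u\psi_\sigma(\bar u)=0.$$
The $t$-exponent of the term is $-\beta+\sum k_u\operatorname{ht}(u)$, so it is at most $-\beta$.

Suppose equality holds. Extend $k$ to $\mathcal G$ by $k_{\hat e_j}=-\sum_vk_{\hat v}v_j$ for $j\in J$. Then $\sum_{u\in\mathcal G}k_uu=0$. Take $m$ as in (T1) for the cone $\sigma\cup\hat e_J$. We get
$$\operatorname{wt}\zeta^l-\operatorname{wt}\zeta^{-c}=\sum_{u\in\mathcal G}k_u\omega(u)=\sum_{u\in\mathcal G}k_u(\omega(u)-m(u))\ge0.$$
Equality forces $k$ to be supported on the linearly independent set $\sigma\cup\hat e_J$, and hence $k=0$. ∎

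### 5.3. Proof of Theorem 2.3

The polynomial $b=b_{f,0}\in\mathbb Q[s]$ satisfies an identity
$$\phi(x)\,b(s)f^s=P(x,\partial_x,s)f^{s+1},$$
where $\phi$ is a polynomial with $\phi(0)=1$ and $P$ has polynomial coefficients. Apply to the coefficients a $\mathbb Q(a)$-linear projection $\mathbb C\to\mathbb Q(a)$ fixing $1$, and clear denominators. Since the $a_v$ are algebraically independent, we obtain such an identity with $\phi$ and $P$ polynomial in the variables $a$, and with $\phi(a,0)\neq0$.

Evaluate at $s=k\in\mathbb N$, multiply by $t^k/k!$, and sum over $k$. This gives
$$\phi\,b(t\partial_t)e^{tf}=P(a,x,\partial_x,t\partial_t)\,\partial_te^{tf}.$$
Applying (10) yields
$$\widehat\phi\;b(t\partial_t)\Phi_{\mathbf 1}=\widehat P\,\partial_t\Phi_{\mathbf 1},$$
where a hat denotes the substitution $x_i\mapsto\partial_{\eta_i}$, $\partial_{x_i}\mapsto-\eta_i$ for $i\in I$. By Lemma 5.2, all $t$-exponents on the right are at most $-\beta-1$. Hence
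$$b(t\partial_t)\,\widehat\phi\,\Phi^0=0.$$

Suppose $b(-\beta)\ne0$. Then $b(t\partial_t)$ is injective on $t^{-\beta}\mathbb C[\log t]$, so $\widehat\phi\,\Phi^0=0$.

As $\delta\to0$, the weights of the $a_v$ tend to $0$, while those of the operators $x_j$ and $\partial_{\eta_i}$ tend to $1$. Since $\phi(a,0)\neq0$, for small $\delta$ the lowest weight part of $\widehat\phi$ is a nonzero polynomial $\phi_0(a)$. By Lemma 5.2, the lowest weight part of $\widehat\phi\,\Phi^0$ is $C\phi_0(a)\zeta^{-c}\neq0$. This contradiction proves the theorem. ∎

## 6. Proofs of the main theorems

The number $-1$ is always a root of $b_{f,0}$, and $1$ is always a nearby eigenvalue. By Theorem 2.2, it remains to treat the finitely many $\beta$ for which $\mathcal T$ has a $\beta$-critical cone. Fix such a $\beta$. Recall that $\mathcal T$ does not depend on the coefficients of $f$.

### Proof of Theorem B

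Nondegeneracy holds on a dense Zariski open set. Theorem 2.3 gives the root $-\beta$ on the Zariski dense set of algebraically independent coefficient vectors. The result now follows from the generic constancy of local Bernstein–Sato polynomials [Ba]. We include the short argument needed here.

Let $\mathcal D$ be the Weyl algebra in $x$ over $\mathbb C[a,s]$. Put
$$\mathcal Q=\mathcal Df^s/\mathcal Df^{s+1},\qquad\mathcal Q'=\mathcal Q/(s+\beta)\mathcal Q.$$
By generic freeness, after inverting a nonzero polynomial in $a$, the associated graded modules of $\mathcal Q$ and $\mathcal Q'$ for the order filtration are free over the parameter ring.

Over that ring, $\mathbb C[a,x,s,f^{-1}]f^s/\mathcal Df^s$ is a union of iterated extensions of copies of $\mathcal Q$, so it is flat. Hence the formation of $\mathcal Df^s$, $\mathcal Q'$ and $\operatorname{gr}\mathcal Q'$ commutes with specialization of $a$ on this open set.

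There, $b_{f,0}(-\beta)=0$ holds exactly when $(a,0)$ lies in the support of the cyclic $\mathbb C[a,x]$-module $\operatorname{gr}_0\mathcal Q'$. This is a closed condition that holds on a dense set, so it holds everywhere on the open set. ∎

### Proof of Theorem A

Let $f$ be nondegenerate. Choose $f'$ with the same support and with coefficients algebraically independent over the field generated by those of $f$. Put $F(x,z)=f(x)+zf'(x)$ and $\lambda=e^{-2\pi i\beta}$.

For rational $z\ne0$, the coefficients of $F(\cdot,z)$ are algebraically independent over $\mathbb Q$. By Theorem 2.3 and the Malgrange–Kashiwara theorem, $\lambda$ is a nearby eigenvalue of $F(\cdot,z)$. We show that it persists at $z=0$.

Take a smooth refinement of the normal fan of the Newton polyhedron that does not subdivide the faces of the orthant on which $N$ vanishes. Let $\pi$ be the corresponding toric modification, times the identity in $z$. It is an isomorphism away from $F^{-1}(0)$. By nondegeneracy of $f$, near each point above $(0,0)$ there are coordinates, including $z$, in which $F\circ\pi$ is a monomial not involving $z$.

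Let $\mathcal P$ be the generalized $\lambda$-eigenspace of the nearby cycle complex $\psi_F\mathbb C$. The local product structure and proper base change give two facts near $(0,0)$:

- the restriction of $\mathcal P$ to each slice $z=\text{const}$ is the $\lambda$-part of the nearby cycles of $F(\cdot,z)$;
- $\psi_z\mathcal P\cong\mathcal P|_{z=0}$.

Let $\Sigma$ be the closure of $\operatorname{Supp}\mathcal P\setminus\{z=0\}$. By the first fact, $(0,0)\in\Sigma$. Choose a Whitney stratification adapted to $\mathcal P$, $\Sigma$ and $\{z=0\}$. Arbitrarily close to the origin, choose a point $p$ in a stratum that is open in $\Sigma\cap\{z=0\}$.

A normal slice to this stratum at $p$ meets $\Sigma$ in a curve on which $z$ is finite. The stalk $(\psi_z\mathcal P)_p$ can be computed on the slice. It is the direct sum of the stalks of $\mathcal P$ at the finitely many points of the curve with $z=\varepsilon$, for small $\varepsilon\ne0$. Since the punctured curve is the support of $\mathcal P$ on the slice away from $z=0$, this sum is nonzero.

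By the second fact, $\mathcal P_p\ne0$. So $\lambda$ is a monodromy eigenvalue of $f$ at $p$. As $p$ can be taken arbitrarily close to $0$, it is a nearby eigenvalue. ∎
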